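\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bE{\mathbb{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Nonexistence of strong solutions]
{Nonexistence of strong solutions for stochastic heat equations
below the Mytnik--Perkins exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation in $\bR^d$ whose noise is white in
time and has spatial covariance $|x-y|^{-\beta}$, and whose noise coefficient
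behaves like $u^\gamma$. Pathwise uniqueness is known for
$\gamma>1/2+\beta/4$. We prove that this exponent, conjectured by Mytnik and
Perkins, cannot be lowered. For every smaller $\gamma$, in every dimension,
and from every bounded continuous nonnegative initial condition, the equation
with a nonzero nonnegative source has no strong solution, and for the equation
without source uniqueness in law fails. The results also cover space-time white
noise on the line, where they give pathwise nonuniqueness of nonnegative
solutions with a source for all $\gamma<3/4$.
\end{abstract}

\maketitle

\mysection{Introduction}

Two equations will show what this paper is about. The first one is
\begin{equation}\label{1.1}
du=\tfrac12\Delta u\,dt+|u|^{2/3}\,dW,\quad u(0,x)=0,\quad x\in\bR^3,
\end{equation}
where the noise is white in time and has spatial covariance $|x-y|^{-1}$.
It is solved by $u=0$, and one would like to know whether there are other
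solutions. The second one is
\begin{equation}\label{1.2}
du=\big(\tfrac12u_{xx}+1\big)\,dt+(u_+)^{2/3}\,dW,\quad u(0,x)=1,\quad x\in\bR,
\end{equation}
with space-time white noise. All its solutions are nonnegative. On replacing
$(u_+)^{2/3}$ by Lipschitz functions we get a tight sequence of strong
solutions $u_n$, whose weak limits solve \eqref{1.2}. By analogy with It\^o's
equations on the line one might hope that the $u_n$ converge in probability.
We will see that \eqref{1.1} has a nonzero solution, and that \eqref{1.2} has
no strong solution, so that no subsequence of $u_n$ converges in probability.

Both examples are of the form
\begin{equation}\label{1.3}
du=\big(\tfrac12\Delta u+b\big)\,dt+\sigma(u)\,dW,\quad x\in\bR^d,
\end{equation}
where $\sigma$ is H\"older continuous with exponent $\gamma$ and the spatial
covariance of $W$ is $|x-y|^{-\beta}$, $0<\beta<2\wedge d$. White noise on the
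line corresponds to $d=\beta=1$. Mytnik, Perkins and Sturm \cite{MPS} proved
pathwise uniqueness for colored noise when $\gamma>(1+\beta)/2$. Mytnik and
Perkins \cite{MP} proved it for white noise when $\gamma>3/4$, and they
conjectured that for colored noise the threshold is
\begin{equation}\label{1.4}
\gamma=\tfrac12+\tfrac\beta4 .
\end{equation}
Uniqueness above this value was established by Rippl and Sturm \cite{RS}. For
white noise the endpoint $\gamma=3/4$ is treated by Li, Xiong and Yang
\cite{LXY}.

The counterexamples known to us concern white noise on the line. Mueller,
Mytnik and Perkins \cite{MMP} constructed, for $\sigma(u)=|u|^\gamma$, $b=0$
and every $\gamma<3/4$, a nonzero signed solution starting from zero. Among
nonnegative solutions with a source $b\geq0$, pathwise nonuniqueness is due to
Burdzy, Mueller and Perkins \cite{BMP} for $\gamma<1/2$ and to Chen \cite{Ch}
for $\gamma=1/2$. The recent preprint \cite{SBM} removes the source in the case
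$\gamma=1/2$ of super-Brownian motion. For the related Volterra equation with
the square-root coefficient see Neuman \cite{Neu} and Huber \cite{Hu}.

These results leave two questions, which to our knowledge have been open. Does
uniqueness fail below \eqref{1.4} when the noise is colored and the dimension
is arbitrary? For white noise and $1/2<\gamma<3/4$, does it fail among
nonnegative solutions with a source? We answer both in the affirmative, for
all bounded continuous nonnegative initial data. In the presence of a source
we prove more, namely that strong solutions do not exist.

Our starting point is the following criterion of Gy\"ongy and Krylov
\cite[Lemma 1.1]{GK}.

\begin{lemma}\label{lemma 1.1}
A sequence $Z_n$ of random elements of a Polish space $\bE$ converges in
probability exactly when each pair of its subsequences has a further joint
subsequence $(Z_{l(k)},Z_{m(k)})$ whose laws converge weakly to a measure
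concentrated on the diagonal of $\bE\times\bE$.
\end{lemma}

The idea behind the lemma is to decide a question about strong solutions by
running two approximations on the same noise and looking at their joint limit.
In \cite{GK} pathwise uniqueness puts this limit on the diagonal. We use the
idea in the opposite direction. We show that two copies of the equation keep
away from the diagonal by an amount which does not depend on how little their
noises or their sources differ.

The reason is as follows. On a ball of radius $r$, during time $r^2$, the noise
and the heat flow balance when $u$ is of order $r^\theta$, where
$\theta=(1-\beta/2)/(1-\gamma)$. During the same time the source raises $u$
only by $r^2$. Below \eqref{1.4} we have $\theta<2$. Therefore a nearly empty
ball stays nearly empty most of the time, and the mass supplied to it is
carried by rare bumps. We introduce a quantity $J(r)$ which measures how much
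of this mass the two copies have in common, and we prove that
$$
J(r)\leq NJ(r^{1+\delta})+Nr^\delta .
$$
The scales in the iteration decrease doubly exponentially, so the factor $N$
does no harm. It only remains to make $J$ small at a microscopic scale, and a
slight difference between the copies achieves that. We need neither a
decomposition into clusters nor estimates of their supports.

Several ingredients come from earlier work. Feeding two populations at
interlacing times is the device of \cite{BMP}, \cite{MMP} and \cite{Ch}, and
building a signed solution from two annihilating populations is due to
\cite{MMP}. The exponent $\theta$ governs the regularity near zeros in
\cite{MPS} and \cite{MP}. Testing strong solvability with slightly decorrelated
noises goes back to Tsirelson \cite{Ts}, and our use of it was suggested by
Warren's treatment of sticky Brownian motion \cite{War}. The function
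$(xy)^{1/(1+\varrho)}$ in Lemma \ref{lemma 4.1} is familiar from the martingale
proof of hypercontractivity (Neveu \cite{Ne}).

Section \ref{section 2} contains the statements of our results, Theorems
\ref{theorem 2.3} and \ref{theorem 2.5}. In Section \ref{section 3} we estimate
the mass of one field in a small ball, and in Section \ref{section 4} we
estimate $J$. The two theorems are proved in Sections \ref{section 5} and
\ref{section 6}.

\mysection{Formulation of the results}\label{section 2}

We fix $T\in(0,1]$ and let time run over $[0,T]$. We write $(f,h)$ for the
integral of $fh$ over $\bR^d$, $B_r(y)$ for the open ball, $B_r=B_r(0)$,
$p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$, $S_tf=p_t*f$, and $\|\cdot\|_p$ for the
norm in $L_p(\Omega)$. Throughout the paper either
$$
Q(f,h)=\int\!\!\int|x-y|^{-\beta}f(x)h(y)\,dxdy,\quad 0<\beta<2\wedge d,
$$
or $Q(f,h)=(f,h)$ and $d=\beta=1$. Set $\nu=(2-\beta)/4$.

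A \emph{Wiener noise} on a stochastic basis $(\Omega,\cF,P,(\cF_t))$ is a linear
family $W_t(f)$, $f\in C_0^\infty(\bR^d)$, of continuous martingales starting
from zero such that $\langle W(f),W(h)\rangle_t=tQ(f,h)$. It is determined by
the independent Wiener processes $W(e_k)$, where $e_k$ is an orthonormal basis
for $Q$, and so it is a random element of a Polish space. Its completed
filtration is denoted by $\cF^W_t$.

By a \emph{field} we mean a predictable function $f(t,x)$ such that
$\sup_{t,x}\|f(t,x)\|_p<\infty$ for all $p<\infty$. For fields $u,f,g$, with $u$
continuous in $(t,x)$, we write
\begin{equation}\label{2.1}
du=\big(\tfrac12\Delta u+f\big)\,dt+g\,dW
\end{equation}
if for every $\phi\in C_0^\infty(\bR^d)$, almost surely for all $t$,
$$
(u(t),\phi)=(u(0),\phi)+\int_0^t\big[(u,\tfrac12\Delta\phi)+(f,\phi)\big]\,ds
+\int_0^t\!\!\int\phi g\,dW .
$$
The last term is a martingale with bracket $\int_0^tQ(\phi g,\phi g)\,ds$.

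We take three standard facts for granted (see \cite{Wa}, \cite{Sh}, \cite{Da},
\cite{SS}). First, \eqref{2.1} is equivalent to the validity, for $s\leq t$, of
\begin{equation}\label{2.2}
u(t)=S_{t-s}u(s)+\int_s^tS_{t-\rho}f(\rho)\,d\rho+I_{s,t},
\end{equation}
where
$$
I_{s,t}(x)=\int_s^t\!\!\int p_{t-\rho}(x-y)g(\rho,y)\,W(d\rho,dy).
$$
Second, for $p\geq2$,
\begin{equation}\label{2.3}
\|I_{0,t}(x)-I_{0,t'}(x')\|_p\leq N(d,\beta,p)
\big(|t-t'|^{1/2}+|x-x'|\big)^\nu\sup_{s,y}\|g(s,y)\|_p .
\end{equation}
Third, an equation or a finite system of this type, with Lipschitz
nonlinearities, a bounded nonrandom source and bounded continuous nonrandom
initial data, has a unique solution among continuous fields. It is given by
Picard iteration and is $\cF^W_t$-adapted.

Our equation is
\begin{equation}\label{2.4}
du=\big(\tfrac12\Delta u+b(x)\big)\,dt+\sigma(u)\,dW,\quad u(0)=\xi .
\end{equation}
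The assumptions involve a constant $K\geq1$:

($i$) $\sigma$ is continuous on $\bR$, $\sigma(u)=0$ for $u\leq0$, and
$$
K^{-1}(u\wedge1)^\gamma\leq\sigma(u)\leq Ku^\gamma\quad\text{for }u\geq0;
$$

($ii$) $b$ and $\xi$ are nonrandom continuous functions on $\bR^d$ with values
in $[0,K]$;

($iii$) $0<\gamma<1/2+\beta/4$.

\begin{definition}\label{definition 2.1}
A solution of \eqref{2.4} is a continuous field which satisfies this equation
on some stochastic basis with some Wiener noise $W$. It is called strong if it
is $\cF^W_t$-adapted. Pathwise uniqueness means that any two solutions with the
same basis and the same noise are indistinguishable.
\end{definition}

No sign is prescribed in the definition, because nonnegativity is automatic.

\begin{lemma}\label{lemma 2.2}
Let \eqref{2.1} hold with $u(0)\geq0$. Suppose that $f\geq0$ and $g=0$ wherever
$u<0$. Then $u\geq0$ (a.s.).
\end{lemma}

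\begin{proof}
Take $\phi\in C_0^\infty((0,T)\times\bR^d)$. On the event that its support lies
in the open set $\{u<0\}$, the integral $\int\!\!\int\phi g\,dW$ has zero bracket
and hence vanishes. By using countably many $\phi$ we see that, almost surely,
$(\partial_t-\frac12\Delta)u\geq0$ in $\{u<0\}$ in the sense of distributions.
Thus the continuous nonnegative function $u_-$ is subcaloric where it is
positive, and therefore it is subcaloric everywhere. It vanishes at $t=0$. For
$\zeta=\exp(-\sqrt{1+|x|^2})$ we have $\int_0^T(u_-,\zeta)\,dt<\infty$ (a.s.).
Testing against cut-offs of $\zeta$ gives
$(u_-(t),\zeta)\leq N\int_0^t(u_-,\zeta)\,ds$, and Gronwall's inequality yields
$u_-=0$.
\end{proof}

For $n\geq1$ let $\sigma_n(u)=\inf_v(\sigma(v)+n|u-v|)$, which is the largest
minorant of $\sigma$ with Lipschitz constant $n$. Then $\sigma_n\to\sigma$
locally uniformly, $\sigma_n(u)=0$ for $u\leq0$, and
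\begin{equation}\label{2.5}
K^{-1}\min(u^\gamma,nu,1)\leq\sigma_n(u)\leq Ku^\gamma\quad\text{for }u\geq0 .
\end{equation}
On a given basis with a given noise, denote by $u_n$ the solution of
\eqref{2.4} with $\sigma_n$ in place of $\sigma$. We regard $u_n$ as a random
element of $\bE=C([0,T]\times\bR^d)$ with the topology of locally uniform
convergence.

\begin{theorem}\label{theorem 2.3}
Assume (i)--(iii) and let $b\not\equiv0$. Then, however small $T$ is,

(a) equation \eqref{2.4} has no strong solution;

(b) the sequence $u_n$ is tight, but none of its subsequences converges in
probability;

(c) there is a stochastic basis with a Wiener noise on which \eqref{2.4} has
two nonnegative solutions that differ with positive probability.
\end{theorem}

To compare this with the positive results, we recall from \cite{MP} and
\cite{RS} the following statement. If $b$ satisfies ($ii$) and $\sigma$ is
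H\"older continuous with an exponent $\gamma\in(1/2+\beta/4,1]$, then pathwise
uniqueness holds among continuous solutions for which
$\sup_{t,x}e^{-\lambda|x|}|u(t,x)|<\infty$ (a.s.) for every $\lambda>0$. Our
solutions belong to this class by \eqref{2.2}, \eqref{2.3} and Kolmogorov's
criterion.

\begin{corollary}\label{corollary 2.4}
Assume (ii), let $b\not\equiv0$, and let $\sigma(u)=(u_+)^\gamma$, where
$\gamma\in(0,1)$ and $\gamma\ne1/2+\beta/4$. Then each of the following
properties is equivalent to $\gamma>1/2+\beta/4$: equation \eqref{2.4} has a
strong solution; pathwise uniqueness holds for it; $u_n$ converges in
probability.
\end{corollary}

\begin{proof}
For $\gamma<1/2+\beta/4$ all three fail by Theorem \ref{theorem 2.3}. For
$\gamma>1/2+\beta/4$ pathwise uniqueness holds. The proofs of \eqref{3.5} and
Lemma \ref{lemma 5.1} below use only that $\gamma<1$. So $u_n$ is tight and all
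joint limits lie on the diagonal. By Lemmas \ref{lemma 1.1} and
\ref{lemma 5.1}, $u_n$ converges in probability to a strong solution.
\end{proof}

Our second result concerns the equation without source.

\begin{theorem}\label{theorem 2.5}
Assume (i)--(iii). Then the equation
\begin{equation}\label{2.6}
dw=\tfrac12\Delta w\,dt+\sigma(|w|)\,dW,\quad w(0)=\xi,
\end{equation}
has a nonnegative solution, and it also has a solution which takes negative
values with positive probability. In particular, uniqueness in law fails.
\end{theorem}

\begin{remark}
For $\xi=0$ and $\sigma(|w|)=|w|^\gamma$ the second solution is not identically
zero. Since zero is a solution on every basis, pathwise uniqueness fails. With
white noise this case is the theorem of \cite{MMP}. We prove nothing about
the value \eqref{1.4} itself, nor about uniqueness among nonnegative solutions
when $b\equiv0$.
\end{remark}

\mysection{An estimate of local masses}\label{section 3}

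From now on ($iii$) is in force. The letter $N$ stands for constants depending
only on $d,\beta,\gamma,K$, and on $p$ where $L_p$-norms are involved. The words
``$r$ is small'' mean that $0<r\leq r_*$ for a constant $r_*<1$ depending only on
$d,\beta,\gamma,K$. Introduce
$$
\theta=\frac{2\nu}{1-\gamma},\quad \eta=\frac{2-\theta}2,\quad
\kappa=\frac{\eta\nu}{2(d+\nu)},\quad \eps=\frac{\kappa(1-\gamma)}4,\quad
\delta=\frac{\eps}{12d}.
$$
By ($iii$) we have $0<\theta<2$, so all these numbers are positive. Note that
\begin{equation}\label{3.1}
2d\eps\leq\eta,\quad \eps\leq\kappa\leq\eta/2,\quad \delta\theta\leq\kappa,\quad
\delta(d+2+2\eps)\leq\eps .
\end{equation}

Let $\Lambda\in[1,\infty]$. We call a continuous field $u\geq0$
\emph{admissible} if it satisfies \eqref{2.1} with $f=c-a$, where $c,a,g$ are
fields such that
$$
0\leq c\leq K,\quad a\geq0,\quad
K^{-1}\min(u^\gamma,\Lambda u,1)\leq g\leq Ku^\gamma .
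$$
We refer to $c$ as the source. By Lemma \ref{lemma 2.2} and \eqref{2.5},
solutions of \eqref{2.4} are admissible with $\Lambda=\infty$, and $u_n$ is
admissible with $\Lambda=n$. Admissibility is preserved by shifts in space. If
$G\in\cF_s$ and $P(G)>0$, then $u(s+\cdot)$ is admissible on $[0,T-s]$ under
$P(\,\cdot\mid G)$, with the same $K$ and $\Lambda$. Hence all estimates below
have conditional versions. For admissible $u$, formula \eqref{2.2} gives
\begin{equation}\label{3.2}
0\leq u(t)\leq S_{t-s}u(s)+K(t-s)+I_{s,t}.
\end{equation}

We begin with bounds on the natural scale $r^\theta$. Set
$\omega_r(x)=(1+|x|/r)^2$ and
$$
H_{s,t}(z)=\sup_{B_{5r}(z)}|I_{s,t}|
+r^\nu\sup_{x\ne x'\in B_{5r}(z)}\frac{|I_{s,t}(x)-I_{s,t}(x')|}{|x-x'|^\nu}.
$$

\begin{lemma}\label{lemma 3.1}
Let $r\in(0,1]$ and let $u$ be admissible with $u(0)\leq Kr^\theta\omega_r$.
Then for $0\leq s<t\leq r^2\wedge T$, $z\in\bR^d$ and $p\geq2$
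\begin{equation}\label{3.3}
\|H_{s,t}(z)\|_p\leq Nr^\theta\omega_r^\gamma(z)\big((t-s)/r^2\big)^{\nu/4},
\end{equation}
\begin{equation}\label{3.4}
\big\|\sup_x u(t,x)/\omega_r(x)\big\|_p\leq Nr^\theta .
\end{equation}
In particular, if $u$ is admissible and $u(0)\leq K$, then
\begin{equation}\label{3.5}
\sup_{t\leq T,\,x\in\bR^d}\|u(t,x)\|_p\leq N .
\end{equation}
\end{lemma}

\begin{proof}
We may take $p$ large. Let $m$ be the supremum of
$\|u(t,x)\|_p/(r^\theta\omega_r(x))$ over $t\leq r^2\wedge T$ and $x\in\bR^d$. It
is finite, and $\|g(t,x)\|_p\leq K(mr^\theta\omega_r(x))^\gamma$. For nonrandom
$\phi$ the inequalities of Burkholder and Minkowski give
$$
\Big\|\int\!\!\int\phi g\,dW\Big\|_p^2\leq
N\int Q\big(|\phi|\,\|g\|_p,|\phi|\,\|g\|_p\big)\,d\rho .
$$
We have $Q(p_\rho,p_\rho)=N\rho^{-\beta/2}=N\rho^{2\nu-1}$. Also, for
$\rho\leq2r^2$,
$$
S_\rho\omega_r\leq N\omega_r,\qquad
p_\rho(x-y)\omega_r^\gamma(y)\leq N\omega_r^\gamma(x)p_{2\rho}(x-y).
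$$
Consequently,
$$
\|I_{s,t}(x)\|_p\leq Nm^\gamma r^{\theta\gamma}\omega_r^\gamma(x)(t-s)^\nu .
$$
Since $\theta\gamma+2\nu=\theta$ and $r^2\leq r^\theta$, inequality \eqref{3.2}
yields $m\leq N(1+m^\gamma)$. Hence $m\leq N$. (The same way of closing an
estimate is used in \cite[Theorem 4.2]{GK}.)

Next we use
$$
|p_\rho(x-y)-p_\rho(x'-y)|\leq N\big(|x-x'|/\sqrt\rho\,\big)^{3\nu/2}
\big(p_{2\rho}(x-y)+p_{2\rho}(x'-y)\big)
$$
and obtain, for $x,x'\in B_{5r}(z)$,
$$
\|I_{s,t}(x)-I_{s,t}(x')\|_p\leq
Nr^{\theta\gamma}\omega_r^\gamma(z)|x-x'|^{3\nu/2}(t-s)^{\nu/4}.
$$
Kolmogorov's criterion, applied after rescaling the ball, gives \eqref{3.3}.

Let $z$ run over the lattice $(r/\sqrt d)\mathbb Z^d$. By \eqref{3.2} and
\eqref{3.3}, the $p$th power of the left side of \eqref{3.4} is at most
$$
Nr^{\theta p}+N\sum_z\omega_r^{-p}(z)EH^p_{0,t}(z)\leq
Nr^{\theta p}\Big(1+\sum_z\omega_r^{-(1-\gamma)p}(z)\Big)\leq Nr^{\theta p}.
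$$
To get \eqref{3.5} take $r=1$ and move the origin to $x$.
\end{proof}

With a radius $r$ we associate a time, a mass and a smaller radius:
$$
\tau=\tau(r)=r^{2+\eps},\quad F=F(r)=\tau r^d,\quad \bar r=r^{1+\delta}.
$$
We write $\bar\tau=\tau(\bar r)$ and $\bar F=F(\bar r)$. Up to a constant, $F$ is
the mass which a unit source puts into $B_r$ in time $\tau$. We fix smooth
functions $\varphi,\psi$ with $I_{B_1}\leq\varphi\leq I_{B_2}$ and
$I_{B_3}\leq\psi\leq I_{B_4}$, and set $\varphi_{r,y}(x)=\varphi((x-y)/r)$,
$\varphi_r=\varphi_{r,0}$, $\psi_r(x)=\psi(x/r)$.

\begin{definition}
A continuous function $h\geq0$ is \emph{$(r,y)$-quiet} if
$$
h(x)\leq r^\theta\omega_r(x-y)\quad\text{for all }x,\qquad
\int_{B_{6r}(y)}h\,dx\leq r^\eps F(r).
$$
\end{definition}

The next result says that a field which is quiet at one scale soon becomes
quiet at the next one. Its proof uses the bound
\begin{equation}\label{3.6}
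Q(h,h)\geq(2R)^{-\beta}\Big(\int h\,dx\Big)^2,
\end{equation}
valid in both our cases for $h\geq0$ vanishing outside a ball of radius $R$.

\begin{theorem}\label{theorem 3.3}
Let $r$ be small, $\tau\leq T$, and let $u$ be admissible with $u(0)$ being
$(r,0)$-quiet (a.s.).

(a) For $t\leq\tau$ we have $E\int_{B_{5r}}u(t)\,dx\leq NF$.

(b) Let $\Lambda\geq r^{-2}$ and $t\in[r^{2+2\eps},\tau]$. Then, outside an event
of probability at most $Nr^\eps$, the function $u(t)$ is $(\bar r,y)$-quiet for
all $y\in B_{2r}$ and
\begin{equation}\label{3.7}
\int_{B_{3r}}u(t)\,dx\leq\bar r^{\,\eps}\bar F .
\end{equation}
\end{theorem}

\begin{proof}
Since $\tau/r^2=r^\eps$, Gaussian tails and the pointwise bound on $u(0)$ show
that for $t\leq\tau$
\begin{equation}\label{3.8}
S_tu(0)\leq S_t\big(u(0)I_{B_{6r}}\big)+Nr^3\quad\text{on }B_{5r}.
\end{equation}
Together with \eqref{3.2} and $EI_{0,t}=0$ this proves (a). We prove (b) in three
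steps, using the notation $t_*=r^{2+4\eps}$.

\emph{Step 1.} Let $\Gamma_s=\{\sup_{B_{4r}}u(s)\leq r^{\theta+\kappa}\}$. We
claim that
\begin{equation}\label{3.9}
P(\Gamma_s^c)\leq Nr^\eps\quad\text{for }s\in[t_*,\tau].
\end{equation}
By \eqref{3.8} and \eqref{3.1}, on $B_{5r}$ we have
$$
S_su(0)+Ks\leq Ns^{-d/2}r^{d+2}+Nr^2\leq Nr^{2-2d\eps}\leq Nr^{\theta+\eta}.
$$
Thus, by \eqref{3.2}, the centered variable $I_{0,s}(x)$ is bounded from below by
$-Nr^{\theta+\eta}$. It follows that $E|I_{0,s}(x)|\leq Nr^{\theta+\eta}$ for
$x\in B_{5r}$. Comparing $I_{0,s}(x)$ with its average over $B_{\lambda r}(x)$,
where $\lambda\in(0,1]$, we find
$$
\sup_{B_{4r}}|I_{0,s}|\leq N(\lambda r)^{-d}\int_{B_{5r}}|I_{0,s}|\,dx
+\lambda^\nu H_{0,s}(0).
$$
Take $\lambda=r^{\eta/(d+\nu)}$. Then \eqref{3.3} and \eqref{3.2} give
$E\sup_{B_{4r}}u(s)\leq Nr^{\theta+2\kappa}$, and \eqref{3.9} follows from
Chebyshev's inequality.

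\emph{Step 2.} The process $\mu(s)=(u(s),\psi_r)$ is a nonnegative
semimartingale. Its drift is at most
$$
D(s)=Nr^d+Nr^{-2}\int_{B_{4r}}u(s)\,dx,
$$
and $ED(s)\leq Nr^d$ by (a). On $\Gamma_s$, because $\Lambda\geq r^{-2}$, we have
$$
g\geq K^{-1}r^{-(\theta+\kappa)(1-\gamma)}u=K^{-1}r^{-2\nu-4\eps}u
\quad\text{in }B_{4r}.
$$
Hence, by \eqref{3.6} and $\beta+4\nu=2$,
\begin{equation}\label{3.10}
d\langle\mu\rangle_s\geq N^{-1}r^{-2-8\eps}\mu^2(s)I_{\Gamma_s}\,ds .
\end{equation}
Put $h=t_*r^d$. It\^o's formula for $\log(h+\mu)$ gives
$$
\frac12E\int_0^\tau\frac{d\langle\mu\rangle_s}{(h+\mu(s))^2}\leq
\frac1h\Big(E\mu(0)+E\int_0^\tau D\,ds\Big)\leq\frac{NF}h=Nr^{-3\eps}.
$$
Combining this with \eqref{3.10} we get
$$
\int_0^\tau P\big(\{\mu(s)>h\}\cap\Gamma_s\big)\,ds\leq Nr^{2+5\eps}=Nr^\eps t_* .
$$
For small $r$ we have $t\geq2t_*$. So, in view of \eqref{3.9}, there exists
$s\in[t-t_*,t]$ with $P(\mu(s)>h)\leq Nr^\eps$. For this $s$
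$$
E\mu(t)I_{\mu(s)\leq h}\leq h+E\int_s^tD\,d\rho\leq Nh,
$$
and therefore $P(\mu(t)>r^{-\eps}h)\leq Nr^\eps$. By \eqref{3.1},
$r^{-\eps}h=r^{d+2+3\eps}\leq\bar r^{\,\eps}\bar F$. This gives \eqref{3.7}. It
also gives the integral condition in the definition of quietness, since
$B_{6\bar r}(y)\subset B_{3r}$ for $y\in B_{2r}$ and small $r$.

\emph{Step 3.} It remains to check that
$u(t,x)\leq\bar r^{\,\theta}\omega_{\bar r}(x-y)$ for all $x$ and $y\in B_{2r}$.
For $x\in B_{4r}$ this holds on $\Gamma_t$, because $\delta\theta\leq\kappa$. For
$|x|\geq4r$ we have $|x-y|\geq\frac25(r+|x|)$, so that
$$
\bar r^{\,\theta}\omega_{\bar r}(x-y)\geq
\tfrac17r^{-\delta(2-\theta)}r^\theta\omega_r(x).
$$
By \eqref{3.4} with a sufficiently large $p$, the probability that $u(t)$
exceeds the right side somewhere is at most $Nr^\eps$.
\end{proof}

To deal with general initial data we need to know that a quiet state is reached
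with positive probability.

\begin{lemma}\label{lemma 3.4}
For every small $r$ there is $\pi>0$, depending only on $r,T,d,\beta,\gamma,K$,
with the following property. If $u$ is admissible and $u(0)\leq K$, then for some
nonrandom $s\leq T/2$ the function $u(s)$ is $(r,0)$-quiet with probability at
least $\pi$.
\end{lemma}

\begin{proof}
Let $k$ be the function such that $Q(\cdot,\varphi)=(\cdot,k)$. It is bounded and
nonnegative, and $k\geq1/N$ on $B_1$. For $n\geq1$ define
$$
dP_n=\exp\big(-nW_T(\varphi)-\tfrac12n^2TQ(\varphi,\varphi)\big)\,dP .
$$
By Girsanov's theorem $u$ is admissible under $P_n$, with a new Wiener noise and
with $a+nkg$ in place of $a$. So Lemma \ref{lemma 3.1} with $r=1$ applies under
$P_n$, with constants independent of $n$. Testing the equation with $\varphi$ and
using $g\geq K^{-1}(u\wedge1)$, we obtain
$$
E_n\int_0^T\!\!\int_{B_1}u\wedge1\,dxdt\leq N/n .
$$
Since $u\leq(1+u)(u\wedge1)^{1/2}$, estimate \eqref{3.5} shows that
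$E_n\int_{B_1}u(s_0)\,dx\leq N(nT)^{-1/2}$ for some $s_0\leq T/4$. Let
$0<\rho\leq T/4$ and $s=s_0+\rho$. For $|x|\leq1/2$ and $|y|\geq1$ we have
$p_\rho(x-y)\leq2^dp_{4\rho}(y)$. Hence \eqref{3.2}, \eqref{3.3} and \eqref{3.5}
yield
$$
E_n\sup_{B_{1/2}}u(s)\leq N\rho^{-d/2}(nT)^{-1/2}
+N\int_{|y|\geq1}p_{4\rho}(y)\,dy+K\rho+N\rho^{\nu/4}.
$$
Let $r\leq1/12$. By choosing first $\rho$ and then $n$, we can ensure that with
$P_n$-probability at least $3/4$
$$
\sup_{B_{1/2}}u(s)\leq r^\theta,\qquad\int_{B_{6r}}u(s)\,dx\leq r^\eps F .
$$
For $|x|\geq1/2$ we have $r^\theta\omega_r(x)\geq r^{\theta-2}\omega_1(x)/9$. If
$r$ is small, then by \eqref{3.4} the last function dominates $u(s)$ with
$P_n$-probability at least $3/4$. Thus the event $G$ that $u(s)$ is
$(r,0)$-quiet satisfies $P_n(G)\geq1/2$. By the Cauchy--Schwarz inequality,
$P(G)\geq\frac14\exp(-n^2Q(\varphi,\varphi))$.
\end{proof}

\mysection{An estimate of the overlap of two fields}\label{section 4}

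We first show that two nonnegative martingales which are not perfectly
correlated are unlikely to be large together.

\begin{lemma}\label{lemma 4.1}
Let $\varrho\in[0,1)$, $q=1/(1+\varrho)$, and $t_0,k,h>0$. Let $X,Y$ be
nonnegative It\^o processes on $[0,t_0]$ with $X(0),Y(0)\leq kt_0$. Suppose that
both drifts are at most $k+D(t)$, where $D\geq0$, and that
$$
\frac{d\langle X,Y\rangle}{dt}\leq\varrho
\Big(\frac{d\langle X\rangle}{dt}\,\frac{d\langle Y\rangle}{dt}\Big)^{1/2}.
$$
Then for $V=X(t_0)\wedge Y(t_0)$
$$
EVI_{V>h}\leq3h^{1-2q}(3kt_0)^{2q}+6E\int_0^{t_0}D\,dt .
$$
\end{lemma}

\begin{proof}
The processes $\tilde X=X+k(2t_0-t)$ and $\tilde Y=Y+k(2t_0-t)$ are strictly
positive, and their drifts are at most $D$. For $x,y>0$ set
$$
\chi(x,y)=h^{1-2q}(xy)^q,\qquad\Phi(x,y)=\big(x^{-1}+y^{-1}+\chi^{-1}\big)^{-1}.
$$
Let $\alpha_1^2=\tilde X^{-2}d\langle X\rangle/dt$ and
$\alpha_2^2=\tilde Y^{-2}d\langle Y\rangle/dt$, with $\alpha_i\geq0$. Since
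$q\varrho=1-q$, the second order term in It\^o's formula for
$\chi(\tilde X,\tilde Y)$ is at most
$$
\tfrac12\chi\big[q(q-1)(\alpha_1^2+\alpha_2^2)+2q^2\varrho\alpha_1\alpha_2\big]
=-\tfrac12\chi q(1-q)(\alpha_1-\alpha_2)^2\leq0 .
$$
The function $\Phi$ is a concave increasing function of $(x,y,\chi)$. Hence the
second order term for $\Phi(\tilde X,\tilde Y)$ is also nonpositive. Furthermore,
$$
0\leq\Phi_x=\frac\Phi x\Big(\frac\Phi x+q\frac\Phi\chi\Big)\leq1,
$$
and likewise for $\Phi_y$. By localization and Fatou's lemma,
$$
E\Phi(\tilde X,\tilde Y)(t_0)\leq h^{1-2q}(3kt_0)^{2q}+2E\int_0^{t_0}D\,dt .
$$
Finally, if $x\wedge y>h$, then $\chi\geq x\wedge y$ because $2q>1$, and so
$\Phi\geq(x\wedge y)/3$.
\end{proof}

In the rest of the section $u$ and $v$ are admissible fields on one stochastic
basis, with the same $K$, $\Lambda$ and \emph{the same field $a$}. Their sources
are $c,c'$, their noise coefficients are $g,g'$, and their Wiener noises $W,W'$
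satisfy
\begin{equation}\label{4.1}
\langle W(f),W'(h)\rangle_t=\varrho\,tQ(f,h)
\end{equation}
for a constant $\varrho\in[-1,1]$. For $s+\tau(r)\leq T$ introduce the overlap
$$
Z(s,r,y)=\big(u(s+\tau),\varphi_{r,y}\big)\wedge\big(v(s+\tau),\varphi_{r,y}\big)
+\int_s^{s+\tau}(a,\varphi_{r,y})\,dt,
$$
and set
$$
J(r)=\sup E\big(Z(s,r,y)\mid G\big)/F(r).
$$
The supremum is taken over all such $s$, all $y\in\bR^d$, and all $G\in\cF_s$ of
positive probability on which both $u(s)$ and $v(s)$ are $(r,y)$-quiet. It is
zero if there are none.

Shifting and conditioning do not increase $J$ at any scale. So, when estimating
$J(r)$, we may assume that $s=0$, $y=0$, and that $u(0),v(0)$ are $(r,0)$-quiet
(a.s.). In this situation we use the notation
$$
X(t)=(u(t),\varphi_r),\quad Y(t)=(v(t),\varphi_r),\quad
A(t)=\int_0^t(a,\varphi_r)\,d\rho .
$$
The drifts of $X+A$ and $Y+A$ differ from $(c,\varphi_r)$ and $(c',\varphi_r)$,
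respectively, by at most
$$
L(t)=Nr^{-2}\int_{B_{2r}}(u+v)(t)\,dx .
$$
For small $r$, quietness and Theorem \ref{theorem 3.3} (a) give
\begin{equation}\label{4.2}
X(0)\vee Y(0)\leq r^\eps F,\qquad E\int_0^\tau L\,dt\leq Nr^\eps F .
\end{equation}

\begin{theorem}\label{theorem 4.2}
There is a constant $N_0$, depending only on $d,\beta,\gamma,K$, such that the
following holds for small $r$. If $n\geq1$, $r_n=r^{(1+\delta)^n}$ and
$\Lambda\geq r_n^{-2}$, then
\begin{equation}\label{4.3}
J(r)\leq N_0r^\delta+N_0^nJ(r_n).
\end{equation}
\end{theorem}

\begin{proof}
It suffices to prove that for small $r$ and $\Lambda\geq r^{-2}$
\begin{equation}\label{4.4}
J(r)\leq N_1J(\bar r)+N_1r^\delta .
\end{equation}
Indeed, $r_m^\delta\leq r^\delta r^{m\delta^2}$, so that
$\sum_{m\geq0}N_1^{m+1}r_m^\delta\leq2N_1r^\delta$ for small $r$, and iteration
gives \eqref{4.3}.

Put $z=(X+A)\wedge(Y+A)$, so that $Z(0,r,0)=z(\tau)$. For $t\leq t'\leq\tau$ the
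concavity of the minimum yields
\begin{equation}\label{4.5}
E\big(z(t')\mid\cF_t\big)-z(t)\leq N(t'-t)r^d
+E\Big(\int_t^{t'}L\,d\rho\;\Big|\;\cF_t\Big).
\end{equation}
Let $t_i=i\bar\tau$, $i=1,\dots,i_*$, where $i_*=\lfloor\tau/\bar\tau\rfloor$. By
\eqref{3.1}, $t_1\geq r^{2+2\eps}$. Denote by $G_i\in\cF_{t_i}$ the event that the
conclusions of Theorem \ref{theorem 3.3} (b) hold at time $t_i$ for both $u$ and
$v$. Then $P(G_i^c)\leq Nr^\eps$.

We apply \eqref{4.5} on $[0,t_1]$, on $[t_{i_*},\tau]$, and, on the event $G_i^c$,
on $[t_i,t_{i+1}]$. On $G_i$ we bound the increment of $z$ over $[t_i,t_{i+1}]$ by
$$
R_i=X(t_{i+1})\wedge Y(t_{i+1})+A(t_{i+1})-A(t_i).
$$
Since $\bar\tau\leq r^\delta\tau$ and $\delta\leq\eps$, by \eqref{4.2} we obtain
$$
Ez(\tau)\leq Nr^\delta F+\sum_{1\leq i<i_*}ER_iI_{G_i}.
$$
As $i_*\bar\tau r^d\leq F$, estimate \eqref{4.4} will follow once we show that
\begin{equation}\label{4.6}
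ER_iI_{G_i}\leq N\bar\tau r^d\big(J(\bar r)+r^\delta\big).
\end{equation}

Set $\ell=2^{-4-1/\beta}\bar r$, and take a maximal set of points $y_j\in B_{2r}$
at mutual distances at least $\ell$. There are at most $N(r/\bar r)^d$ of them,
and $\varphi_r\leq\sum_j\varphi_{\ell,y_j}$. Let $X_j=(u,\varphi_{\ell,y_j})$ and
$Y_k=(v,\varphi_{\ell,y_k})$. On nonnegative numbers the minimum is subadditive in
each argument. Therefore
$$
R_i\leq\sum_{j,k}V_{jk}+\sum_j\int_{t_i}^{t_{i+1}}(a,\varphi_{\bar r,y_j})\,dt,
\qquad V_{jk}=X_j(t_{i+1})\wedge Y_k(t_{i+1}).
$$
Call a pair $(j,k)$ near if $|y_j-y_k|\leq\bar r/2$, and far otherwise.

For each $j$ there are at most $N$ near pairs $(j,k)$. For such a pair both
$\varphi_{\ell,y_j}$ and $\varphi_{\ell,y_k}$ are dominated by
$\varphi_{\bar r,y_j}$. Hence the near pairs, together with the terms containing
$a$, contribute at most $N\sum_jZ(t_i,\bar r,y_j)$. On $G_i$ both fields are
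$(\bar r,y_j)$-quiet at time $t_i$. So the expectation of this sum over $G_i$ is
at most
$$
N(r/\bar r)^dJ(\bar r)\bar F=N\bar\tau r^dJ(\bar r).
$$

Now let $(j,k)$ be far. The nonnegative functions $h_1=g\varphi_{\ell,y_j}$ and
$h_2=g'\varphi_{\ell,y_k}$ vanish outside balls of radius $2\ell$, and the
distance between these balls is at least $\bar r/4$. By \eqref{3.6},
$$
0\leq Q(h_1,h_2)\leq(\bar r/4)^{-\beta}\int h_1\,dx\int h_2\,dx
\leq\tfrac12\big(Q(h_1,h_1)Q(h_2,h_2)\big)^{1/2}.
$$
Thus, whatever $\varrho$ is in \eqref{4.1}, the processes $X_j,Y_k$ satisfy the
bracket condition of Lemma \ref{lemma 4.1} with the constant $1/2$, that is, with
$q=2/3$. We apply that lemma on $[t_i,t_{i+1}]$, conditionally on $G_i$. The
initial values are at most $\bar F$. The drifts are at most $N\bar r^{\,d}+D$,
where
$$
D=N\bar r^{\,-2}\Big(\int_{B_{\bar r}(y_j)}u\,dx+\int_{B_{\bar r}(y_k)}v\,dx\Big).
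$$
By Theorem \ref{theorem 3.3} (a) at the scale $\bar r$, the conditional
expectation of $\int_{t_i}^{t_{i+1}}D\,dt$ is at most $N\bar r^{\,\eps}\bar F$.
With $h=r^{-\eps/2}\bar F$ we get
$$
EV_{jk}I_{V_{jk}>h}I_{G_i}\leq Nr^{\eps/6}\bar F .
$$
On $G_{i+1}$ we have $V_{jk}\leq\bar r^{\,\eps}\bar F$ by \eqref{3.7}. Hence
$$
EV_{jk}I_{V_{jk}\leq h}\leq\bar r^{\,\eps}\bar F+hP(G_{i+1}^c)\leq Nr^{\eps/2}\bar F .
$$
The total contribution of the far pairs is therefore at most
$$
N(r/\bar r)^{2d}r^{\eps/6}\bar F=N\bar\tau r^dr^{\eps/6-d\delta}
=N\bar\tau r^dr^{\eps/12}\leq N\bar\tau r^dr^\delta .
$$
This proves \eqref{4.6} and the theorem.
\end{proof}

Here are two ways of making the last term in \eqref{4.3} negligible.

\begin{lemma}\label{lemma 4.3}
Let $r$ be small.

(a) If $a=0$, $\Lambda=\infty$ and $\varrho\in[0,1)$, then
$J(r)\leq Nr^{\eps(q-1/2)}$, where $q=1/(1+\varrho)$.

(b) If $c,c'$ are nonrandom and on every time interval of length $\tau(r)$ at
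least one of them vanishes almost everywhere, then $J(r)\leq Nr^\eps$.
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{lemma 4.1} to $X,Y$ on $[0,\tau]$, with $k=Nr^d$, $D=L$ and
$h=r^{-\eps/2}F$. By \eqref{4.2}, for $V=X(\tau)\wedge Y(\tau)$ we get
$EV I_{V>h}\leq Nr^{\eps(q-1/2)}F$. By \eqref{3.7} at time $\tau$,
$EVI_{V\leq h}\leq r^\eps F+Nr^\eps h\leq Nr^{\eps/2}F$. It remains to note that
$q\leq1$.

(b) Suppose, for instance, that $c'$ vanishes on $[0,\tau]$. Then by \eqref{4.2}
$$
EZ(0,r,0)\leq E(Y+A)(\tau)\leq EY(0)+E\int_0^\tau L\,dt\leq Nr^\eps F .\qedhere
$$
\end{proof}

\mysection{Proof of Theorem \ref{theorem 2.3}}\label{section 5}

To prove (a), suppose that $u$ is a strong solution. We may assume that the
filtration is $\cF^W_t$ and, after moving the origin, that $b(0)>0$. We have
$u=\Psi(W)$ for a Borel mapping $\Psi$ with values in $\bE$. On a product space
take an independent copy $\tilde W$ of $W$, and for $\varrho\in[0,1)$ set
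$$
W^\varrho=\varrho W+\sqrt{1-\varrho^2}\,\tilde W,\qquad u^\varrho=\Psi(W^\varrho).
$$
Both $W$ and $W^\varrho$ are Wiener noises for the filtration generated by
$(W,\tilde W)$, and they satisfy \eqref{4.1}. The pair $(u^\varrho,W^\varrho)$ has
the same law as $(u,W)$, and $u^\varrho$ is adapted to $W^\varrho$. So $u^\varrho$
solves \eqref{2.4} with the noise $W^\varrho$. Thus Section \ref{section 4} applies
to $u$ and $v=u^\varrho$, with $a=0$ and $\Lambda=\infty$.

For fixed $\varrho<1$, Lemma \ref{lemma 4.3} (a) shows that $N_0^nJ(r_n)\to0$ as
$n\to\infty$. By Theorem \ref{theorem 4.2}, for small $r$,
\begin{equation}\label{5.1}
J(r)\leq N_0r^\delta .
\end{equation}
The important point is that the right side does not depend on $\varrho$.

Fix a small $r$ such that $\tau\leq T/2$ and $b\geq b(0)/2$ on $B_{2r}$. By Lemma
\ref{lemma 3.4} there is $s\leq T/2$ for which the event $G$ that $u(s)$ is
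$(r,0)$-quiet has positive probability. Put $U=(u(s+\tau),\varphi_r)$, and define
$G^\varrho,U^\varrho$ in the same way from $u^\varrho$. By \eqref{5.1},
$$
E(U\wedge U^\varrho)I_{G\cap G^\varrho}\leq N_0r^\delta F\,P(G).
$$
As $\varrho\uparrow1$, we have $W^\varrho\to W$ (a.s.), and the law of $W^\varrho$
does not change. Hence, by Lusin's theorem, every Borel function of $W^\varrho$
converges in probability to the same function of $W$. Fatou's lemma now gives
$E(U\mid G)\leq N_0r^\delta F$. On the other hand, the equation and \eqref{4.2}
imply
$$
E(U\mid G)\geq\tau(b,\varphi_r)-Nr^\eps F\geq
F\Big(\tfrac12b(0)\int\varphi\,dx-Nr^\eps\Big).
$$
For sufficiently small $r$ these two bounds are incompatible. This proves (a).

For the other assertions, and for the next section, we need to pass to the
limit in approximating equations.

\begin{lemma}\label{lemma 5.1}
Assume (ii), and let $\Sigma$ be a continuous function of at most linear growth.
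Let $w_n$ be continuous fields on one stochastic basis such that
$$
dw_n=\big(\tfrac12\Delta w_n+b+k_n(t)\big)\,dt+g_n\,dW,\quad w_n(0)=\xi,
$$
where $k_n$ are bounded and nonrandom and $\sup_t|\int_0^tk_n\,ds|\to0$. Suppose
that $\sup_{n,t,x}\|g_n(t,x)\|_p<\infty$ for all $p$, and that
$g_n-\Sigma(w_n)\to0$ in measure on $\Omega\times[0,T]\times B_R$ for all $R$.

Then $w_n$ is tight in $\bE$. If $l(j),m(j)\to\infty$ and $(w_{l(j)},w_{m(j)},W)$
converges weakly to $(w,w',\hat W)$, then $\hat W$ is a Wiener noise for the
filtration generated by this triple, and both $w$ and $w'$ solve \eqref{2.4} with
$\Sigma,\hat W$ in place of $\sigma,W$.
\end{lemma}

\begin{proof}
Tightness and uniform bounds on the moments of $w_n$ follow from \eqref{2.2} and
\eqref{2.3}. By Fatou's lemma the limits are fields. For
$\phi,f\in C_0^\infty(\bR^d)$ the process
$$
M_n(t)=(w_n(t)-\xi,\phi)-\int_0^t\big[(w_n,\tfrac12\Delta\phi)+(b+k_n,\phi)\big]\,ds
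$$
is a martingale with
$$
d\langle M_n\rangle=Q(\phi g_n,\phi g_n)\,dt,\qquad
d\langle M_n,W(f)\rangle=Q(\phi g_n,f)\,dt .
$$
On functions supported in a fixed ball, $Q$ is bounded in the $L_2$-norm. So
replacing $g_n$ by $\Sigma(w_n)$ changes these brackets by quantities tending to
zero in $L_1(\Omega)$. By uniform integrability, the martingale identities,
tested with bounded continuous functions of the past of the triple, pass to the
limit. Hence $\hat W$ is a Wiener noise, and the process $M$ built from $w$ is a
martingale with
$$
d\langle M\rangle=Q\big(\phi\Sigma(w),\phi\Sigma(w)\big)\,dt,\qquad
d\langle M,\hat W(f)\rangle=Q\big(\phi\Sigma(w),f\big)\,dt .
$$
It follows that $M-\int\!\!\int\phi\Sigma(w)\,d\hat W$ has zero bracket, which is
the equation for $w$. The same argument applies to $w'$.
\end{proof}

By \eqref{3.5} and the locally uniform convergence of $\sigma_n$, the lemma applies
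to $u_n$, with $\Sigma=\sigma$ and $k_n=0$. So $u_n$ is tight. If a subsequence
converged in probability, its limit would be an $\cF^W_t$-adapted solution,
contrary to (a). This proves (b).

By (b) and Lemma \ref{lemma 1.1}, there is a pair of subsequences of $u_n$ none of
whose joint weak limits is concentrated on the diagonal. By tightness we can
select from it a sequence along which $(u_{l(j)},u_{m(j)},W)$ converges weakly. By
Lemma \ref{lemma 5.1} the limit consists of two solutions and their common noise.
These solutions are nonnegative and differ with positive probability, which
proves (c). \qed

\mysection{Proof of Theorem \ref{theorem 2.5}}\label{section 6}

In this section $u_n$ denotes the approximations of Section \ref{section 2} with
$b=0$. By Lemma \ref{lemma 5.1} any of their weak limits is a nonnegative solution
of \eqref{2.6}. To get the second solution we add positive and negative mass at
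alternating times, at a rate which tends to zero weakly.

Fix a small $r$ with $\tau\leq T/2$, to be specified below. For $m\geq1$ let
$r_m=r^{(1+\delta)^m}$, $\tau_m=\tau(r_m)$, and $n=n(m)=\lceil r_m^{-2}\rceil$. By
Lemma \ref{lemma 3.4} there are $s_m\leq T/2$ and $\pi>0$, with $\pi$ independent
of $m$, such that the event $G_m$ that $u_{n}(s_m)$ is $(r,0)$-quiet has
probability at least $\pi$. Let $c_m(t)$ be the indicator of
$$
\bigcup_{j\geq0}\big[s_m+4j\tau_m,\ s_m+(4j+1)\tau_m\big),
$$
and let $c_m'(t)=c_m(t-2\tau_m)$. Consider the Lipschitz system
\begin{align*}
du&=\big(\tfrac12\Delta u+c_m-n(u\wedge v)_+\big)\,dt+\sigma_n(u)\,dW,&u(0)&=\xi,\\
dv&=\big(\tfrac12\Delta v+c_m'-n(u\wedge v)_+\big)\,dt-\sigma_n(v)\,dW,&v(0)&=0 .
\end{align*}
By Lemma \ref{lemma 2.2} both components are nonnegative. They form a pair of the
kind studied in Section \ref{section 4}, with $a=n(u\wedge v)$, $\Lambda=n$,
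$W'=-W$ and $\varrho=-1$. By uniqueness, $(u,v)=(u_n,0)$ on $[0,s_m]$. So on $G_m$
both $u(s_m)$ and $v(s_m)$ are $(r,0)$-quiet.

The intervals on which $c_m=1$ are at distance at least $\tau_m$ from those on
which $c_m'=1$. Hence Lemma \ref{lemma 4.3} (b) applies at the scale $r_m$, and
Theorem \ref{theorem 4.2} gives
\begin{equation}\label{6.1}
J(r)\leq N_0r^\delta+NN_0^mr_m^\eps .
\end{equation}
The last term tends to zero as $m\to\infty$.

Put $w_m=u-v$. Using the identity $(x-y)_-=y-x\wedge y$ we can write
$$
\big(w_m(s_m+\tau),\varphi_r\big)_-
=\big(v(s_m+\tau),\varphi_r\big)+\int_{s_m}^{s_m+\tau}(a,\varphi_r)\,dt-Z(s_m,r,0).
$$
The equation for $v$ and \eqref{4.2} show that the conditional expectation of the
right side, given $G_m$, is at least
$$
r^d\int\varphi\,dx\int_{s_m}^{s_m+\tau}c_m'\,dt-Nr^\eps F-J(r)F .
$$
The time integral tends to $\tau/4$. By \eqref{6.1}, if $r$ has been chosen
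sufficiently small, then
\begin{equation}\label{6.2}
\liminf_{m\to\infty}E\big(w_m(s_m+\tau),\varphi_r\big)_-\geq
\pi F\Big(\tfrac14\int\varphi\,dx-Nr^\delta\Big)>0 .
\end{equation}

It remains to identify the limits of $w_m$. We have
$$
dw_m=\big(\tfrac12\Delta w_m+c_m-c_m'\big)\,dt+g_m\,dW,\qquad
g_m=\sigma_n(u)+\sigma_n(v),
$$
and $|\int_0^t(c_m-c_m')\,ds|\leq\tau_m\to0$. By \eqref{3.5} all moments of $u$, $v$
and $g_m$ are bounded uniformly in $m,t,x$. Testing the equation for $v$ with
$\varphi_R$, we see that for each $R$
$$
\sup_m\,n(m)\,E\int_0^T\!\!\int_{B_R}u\wedge v\,dxdt<\infty .
$$
Thus $u\wedge v\to0$ in measure on $\Omega\times[0,T]\times B_R$. Since
$$
g_m=\sigma_n(|w_m|+u\wedge v)+\sigma_n(u\wedge v),
$$
it follows that $g_m-\sigma(|w_m|)\to0$ in measure on the same set.

By Lemma \ref{lemma 5.1}, applied with $b=0$ and $\Sigma=\sigma(|\cdot|)$, along a
subsequence $w_m$ converges weakly to a solution $w$ of \eqref{2.6}. We may also
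assume that $s_m\to s$. The variables in \eqref{6.2} are bounded in $L_2(\Omega)$,
and therefore $E(w(s+\tau),\varphi_r)_->0$. Hence $w$ takes negative values with
positive probability. \qed

\end{document}
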